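# Eigenvalue density for thin groups from the spectral gap of the ambient lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a geometrically finite subgroup of an arithmetic lattice in $\mathrm{SO}(n,1)$, with critical exponent $\delta$. Oh proved that a congruence cover of prime level and degree $D$ has $O(D^{(\delta-s)/\eta})$ eigenvalues up to $s(n-1-s)$, for some $\eta>0$. We prove this at all levels for every $\eta<\delta-\theta$, where $\theta$ is the spectral bound of the ambient lattice. For subgroups of $\mathrm{SL}_2(\mathbb Z)$ we obtain a larger $\eta$, which proves Oh's density conjecture when $\delta\ge 99/128$. For $n\ge4$ we disprove that conjecture. We deduce explicit spectral gaps for $\delta>39/64$ in $\mathrm{SL}_2(\mathbb Z)$, for $\delta>n-2$ when $n\geq4$, and for the Apollonian group.

## 1. Introduction

Put $\mathbb H=\mathbb H^n$, $\rho=(n-1)/2$ and $\lambda_s=s(n-1-s)$. Let $\Lambda=G(\mathbb Z)$ for a $\mathbb Q$-form $G\subset \mathrm{GL}_N$ of $\mathrm{SO}(n,1)^\circ$. For $n=2$ we also allow $\Lambda=\mathrm{SL}_2(\mathbb Z)$. Throughout, $\Gamma<\Lambda$ is torsion-free, geometrically finite and Zariski dense, with critical exponent $\delta>\rho$.

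Let $\Lambda(q)$ be the principal congruence subgroup, $\Gamma(q)=\Gamma\cap\Lambda(q)$, and $D_q=[\Gamma:\Gamma(q)]$. For $s\in(\rho,\delta]$ and $\Gamma'<\Gamma$ of finite index, let $\mathcal N(s,\Gamma')$ be the number of Laplace eigenvalues of $\Gamma'\backslash\mathbb H$ in $[0,\lambda_s]$, with multiplicity.

Fix $o\in\mathbb H$. Write $|\gamma|=d(o,\gamma o)$ and $\Gamma_T=\{\gamma\in\Gamma:|\gamma|\le T\}$, and similarly for other groups. Implied constants may depend on $\Lambda,\Gamma,o$ and the parameters $s,\theta,\eta,\varepsilon$. They never depend on the cover or on $T$.

### 1.1. Previous results

Oh [Oh, Theorem 1.1] proved that for some $\eta>0$,
$$\mathcal N(s,\Gamma(q))\ll D_q^{(\delta-s)/\eta}\qquad(q\text{ prime}).\tag{1}$$
Her $\eta$ is any number below the uniform spectral gap of the family. This gap exists by [BG, BGS, SV] but is not explicit in general. She also conjectured [Oh, Conjectures 1.8 and 1.9] that
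$$\mathcal N(s,\Gamma(q))\ll D_q^{\frac{\delta-s}{\delta-\rho}+\varepsilon},\tag{2}$$
$$\#\Gamma(q)_T\ll e^{(\delta+\varepsilon)T}/D_q+e^{\rho T},\tag{3}$$
and showed that (3) implies (2).

For cocompact arithmetic lattices with $n=2,3$, these bounds are due to Sarnak and Xue [SX]. For thin groups the best results I know are the following.

* **Density.** For integral orthogonal groups, Lutsko [Lu] proved $\mathcal N(s,\Gamma(q))\ll D_q\,q^{-(s-\rho)}$. For convex cocompact $\Gamma$ he improved the saving exponent to $\frac{\delta(s-\rho)}{2(\delta-\rho)}-\varepsilon$. Jakobson and Naud [JN] had earlier obtained a power saving for convex cocompact subgroups of $\mathrm{SL}_2(\mathbb Z)$.
* **Explicit gaps in $\mathrm{SL}_2(\mathbb Z)$.** Gamburd [Ga] excluded new eigenvalues with $s>5/6$ at large prime levels. For Schottky groups with $\delta>4/5$, Calderón and Magee [CM] excluded $s>\delta/6+2/3$ at levels without small prime factors. Soares [So] has conditional results for almost all Hecke covers of prime level.
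* **Explicit gaps for $n\geq3$.** Magee [Ma] excluded new eigenvalues with $s>n-1-\frac{2(n-2)}{n(n+1)}$.

### 1.2. New results

Call $\theta\in[\rho,n-1)$ an *ambient bound* if, for every $q$, we have $\Delta\ge\lambda_\theta$ on the functions of mean zero in $L^2(\Lambda(q)\backslash\mathbb H)$. The following values are known.

* For $n=2$, $\theta=39/64$ [KiS], and for $n=3$, $\theta=39/32$ [BB]. The cocompact cases use the Jacquet–Langlands correspondence. Selberg's conjecture predicts $\theta=\rho$ in these two dimensions.
* For $n\ge4$, $\theta=n-2$, excluding the triality forms for $n=7$ [BC]. This rests on Arthur's classification. Without it, one has $\theta=n-2+7/32$ for groups of quadratic forms [BS, BB].

**Theorem 1.** *Let $\theta<\delta$ be an ambient bound and let $0<\eta<\delta-\theta$. Let $\Gamma'$ be any normal subgroup of $\Gamma$ containing some $\Gamma(q)$, $q\geq1$, and put $D=[\Gamma:\Gamma']$. Then*
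$$\mathcal N(s,\Gamma')\ll D^{(\delta-s)/\eta},\qquad\qquad \#\Gamma'_T\ll e^{(\delta+\varepsilon)T}/D+e^{(\theta+\varepsilon)T}.$$

For lattices, bounds of this form are due to Kelmer and Silberman [KeS]. Theorem 1 shows that for $n=2,3$, Selberg's conjecture implies (2) for every $\Gamma$. It also implies (3) up to a factor $e^{\varepsilon T}$.

The next bound does not need $\delta>\theta$.

**Theorem 2.** *Let $G=\mathrm{SO}_Q^\circ$, where $Q$ is an integral quadratic form of signature $(n,1)$. Then for all $q$,*
$$\mathcal N(s,\Gamma(q))\ll D_q\,q^{-(2s-\delta)}.$$

Cusps are allowed here. The saving exponent is at least twice each of Lutsko's, since $\delta\le2\rho$ and
$$2s-\delta-\frac{\delta(s-\rho)}{\delta-\rho}=\frac{(\delta-s)(2\rho-\delta)}{\delta-\rho}\ge0 .$$

**Theorem 3.** *Let $\Lambda=\mathrm{SL}_2(\mathbb Z)$ and $q\ge1$.*

*(a) Put $\tau=6/(3-\delta)$, unless $\Gamma$ has cusps and $\delta<3/5$, in which case put $\tau=1/(1-\delta)$. Then*
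$$\mathcal N(s,\Gamma(q))\ll q^{3-\tau(2s-\delta)+\varepsilon}.$$

*(b) If $\delta>39/64$, then*
$$\mathcal N(s,\Gamma(q))\ll D_q^{(\delta-s)/\eta_*+\varepsilon},\qquad \eta_*=\frac{(3-\delta)(64\delta-39)}{64\delta+36}.$$

A direct computation gives
$$\eta_*-\Big(\delta-\frac12\Big)=\frac{(1-\delta)(128\delta-99)}{64\delta+36}.$$
So **Oh's conjecture (2) holds unconditionally in $\mathrm{SL}_2(\mathbb Z)$ when $\delta\ge99/128\approx0.773$.** For $99/128<\delta<1$ and $s<\delta$, our exponent is strictly smaller than the conjectured one.

**Theorem 4.** *Let $n\ge4$ and $\varepsilon>0$. There is a torsion-free, geometrically finite, Zariski dense $\Gamma<\mathrm{SO}(n,1)^\circ(\mathbb Z)$ with $n-2<\delta\le n-2+\varepsilon$ such that, for every $s\in(\rho,n-2)$ and all primes $p$,*
$$\mathcal N(s,\Gamma(p))\gg D_p^{2/(n+1)}.$$

For these groups, (1) forces $\eta\le\frac{n+1}2(\delta-n+2)$, while Theorem 1 gives every $\eta<\delta-n+2$. So their best exponent $\eta$ is determined up to the factor $(n+1)/2$. Since $\delta-\rho>(n-3)/2$, taking $\varepsilon$ small shows that **conjectures (2) and (3) are false for every $n\ge4$.**

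**Corollary 5.** *(a) Let $\Lambda=\mathrm{SL}_2(\mathbb Z)$, $\delta>39/64$ and $s>\delta-\eta_*/3$. There is $q_0$ such that, for every $q$, all eigenfunctions on $\Gamma(q)\backslash\mathbb H$ with eigenvalue at most $\lambda_s$ are invariant under $\Gamma(\gcd(q,q_0))$.*

*(b) Let $n\ge3$ and $G=\mathrm{SO}_Q^\circ$, and suppose $\Gamma$ lies in the kernel of the spinor norm. Put $c_3=1/3$, and $c_n=\frac{2(n-2)}{n(n+1)}$ for $n\ge4$. Let $\theta<\delta$ be an ambient bound and let $s>\delta-c_n(\delta-\theta)$. For all large primes $p$, all eigenfunctions on $\Gamma(p)\backslash\mathbb H$ with eigenvalue at most $\lambda_s$ are $\Gamma$-invariant.*

The range of $\delta$ with an explicit gap therefore grows as follows.

| Setting | Previously | Here |
|---|---|---|
| $\mathrm{SL}_2(\mathbb Z)$ | $\delta>5/6$, or $\delta>4/5$ without cusps | $\delta>39/64$ |
| $n=3$ | $\delta>11/6$ | $\delta>39/32$ |
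| $n\ge4$ | $\delta>n-1-c_n$ | $\delta>n-2$ |

Within the old ranges, the new gap is strictly wider whenever $\delta<n-1$. For example, $\delta-\eta_*/3\le 2\delta/3+1/6<\delta/6+2/3$ for $4/5\le\delta<1$.

Part (b) applies to the orientation-preserving subgroup of the Apollonian group, which has $\delta=1.30568\ldots$ [VW]. Its covers of large prime level have no new eigenvalue with $s\ge1.277$.

Conjecture (2) remains conditional on Selberg's conjecture in the other cases with $n=2,3$. Our method gives no spectral gap when $\delta\le\theta$.

### 1.3. Method and credit

We push a nonnegative function on the thin cover down to the ambient congruence manifold, using Herz's majorization principle. This gives an inequality of Nash type: averaging contracts the $L^2$ norm, up to an error controlled by a conserved mass. The main point is that this inequality can be iterated. It then does the job of the $\ell^2$-flattening lemma of [BG], without sum-product estimates.

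Playing density against multiplicity is the strategy of [SX]. Hilbert–Schmidt estimates producing the exponent $2s-\delta$ appear for Schottky groups in [JN, CM]. The arithmetic input in §4 is the one behind Linnik's basic lemma [ELMV]. Theorem 4 adapts the mechanism by which Burger, Li and Sarnak [BLS] produce exceptional eigenvalues from subgroups.

## 2. Ball averages

Let $M=\Gamma\backslash\mathbb H$. We use the following standard facts [LP, Su].

* The spectrum of $M$ in $[0,\rho^2)$ consists of finitely many eigenvalues of finite multiplicity.
* The lowest eigenvalue is $\lambda_\delta$, with a positive $L^2$ eigenfunction $\phi$.
* $\#\Gamma_T\ll e^{\delta T}$.

We pull $\phi$ back to finite covers *without renormalizing it*.

Put $A_Rf(x)=\int_{B(x,R)}f$. For any discrete group $\Xi$, the operator $A_R$ on $L^2(\Xi\backslash\mathbb H)$ is a function of $\Delta$. Its value at $\lambda_s$, for $s\in[\rho,2\rho]\cup(\rho+i\mathbb R)$, is the Selberg transform
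$$h_R(s)=\omega_n\int_0^R(\cosh R-\cosh u)^\rho\cosh((s-\rho)u)\,du,$$
where $\omega_n>0$ is a constant. This formula is obtained by integrating $y^s$ over a ball in the upper half-space. For $R\ge1$ it gives:

* **(H1)** $h_R$ is positive and strictly increasing on $[\rho,2\rho]$, and $|h_R|\le h_R(\rho)$ on $\rho+i\mathbb R$. In particular $A_R\ge-h_R(\rho)$.
* **(H2)** $h_R(s)\asymp_s e^{sR}$ for $s>\rho$, and $h_R(\rho)\ll Re^{\rho R}$.
* **(H3)** $h_R(\delta)\le e^{(\delta-s)R}h_R(s)$ for $\rho\le s\le\delta$.

**Lemma 6 (majorization).** *Let $\Xi_1<\Xi_2$ be discrete groups of isometries. For $f\in L^2(\Xi_1\backslash\mathbb H)$ define a function on $\Xi_2\backslash\mathbb H$ by*
$$f^\sharp(x)=\Big(\sum_{\gamma\in\Xi_1\backslash\Xi_2}|f(\gamma x)|^2\Big)^{1/2}.$$
*Then $\|f^\sharp\|_2=\|f\|_2$, $\ \|f^\sharp\|_1\le\|f\|_1$, and $\|A_Rf\|_2\le\|A_R(f^\sharp)\|_2$.*

*Proof.* The first two claims follow by unfolding, using $\|\cdot\|_{\ell^2}\le\|\cdot\|_{\ell^1}$ for the second. Since $A_Rf(\gamma x)=\int_{B(x,R)}f(\gamma y)\,dy$, Minkowski's inequality gives $(A_Rf)^\sharp\le A_R(f^\sharp)$ pointwise. Take $L^2$ norms. ∎

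**Lemma 7.** *For every $R\ge1$ there is a compact $\Omega\subset M$ with the following property. On every finite cover $M'$ of $M$, the indicator function $\chi$ of the preimage of $\Omega$ satisfies*
$$\|A_R(1-\chi)\|=\|(1-\chi)A_R\|\le2h_R(\rho).$$

*Proof.* The two operators are adjoint, so their norms agree. Pushing down from $M'$ to $M$, we have $((1-\chi)f)^\sharp=(1-\chi)f^\sharp$. By Lemma 6 it therefore suffices to treat $M'=M$.

Let $\Pi$ be the spectral projection of $M$ onto $[0,\rho^2)$. By (H1), $\|A_R(1-\Pi)\|\le h_R(\rho)$. Since $\Pi$ has finite rank, $\|A_R\Pi(1-\chi)\|\to0$ as $\Omega$ exhausts $M$. ∎

This gives a short proof of the collar lemma of [Ga, Ma]. Given $s>\rho$, choose $R$ with $h_R(s)\ge4h_R(\rho)$ and take the corresponding $\Omega$. If $\psi$ is a unit eigenfunction on $M'$ with eigenvalue at most $\lambda_s$, then
$$h_R(s)\|(1-\chi)\psi\|_2\le\|(1-\chi)A_R\psi\|_2\le2h_R(\rho).$$
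Hence
$$\|\chi\psi\|_2^2\ge3/4.\tag{4}$$

## 3. Flattening and the eigenvalue count

In this section $\Gamma'\lhd\Gamma$ contains $\Gamma(q)$, $D=[\Gamma:\Gamma']$, and $M'=\Gamma'\backslash\mathbb H$.

**Proposition 8 (flattening).** *Let $\theta$ be an ambient bound and $0<\eta<\delta-\theta$. Fix $R$ large enough in terms of $n,\delta,\theta,\eta$, and put $S=A_R/h_R(\delta)$. Then for all nonnegative $f\in L^2(M')$ and all integers $m\ge0$,*
$$\|S^mf\|_2\le e^{-\eta Rm}\|f\|_2+C D^{-1/2}\langle f,\phi\rangle,$$
*where $C$ is independent of $\Gamma'$, $f$ and $m$.*

*Proof.* By (H2), for all large $R$ we have $3h_R(\theta)\le e^{-\eta R}h_R(\delta)$. Fix such an $R$, and take $\Omega$ and $\chi$ from Lemma 7.

Let $\Lambda'=\Gamma'\Lambda(q)$ and $X'=\Lambda'\backslash\mathbb H$. Since $\Lambda'\cap\Gamma=\Gamma'$, we have $[\Lambda:\Lambda']\ge D$, so $\operatorname{vol}X'\gg D$. Since $\Lambda'\supset\Lambda(q)$, the operator $A_R$ has norm at most $h_R(\theta)$ on functions of mean zero on $X'$.

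Apply Lemma 6 to $\Gamma'<\Lambda'$ and put $g=(\chi f)^\sharp$. Splitting $g$ into a constant and a function of mean zero gives
$$\|A_R(\chi f)\|_2\le\|A_Rg\|_2\le h_R(\theta)\|g\|_2+h_R(2\rho)(\operatorname{vol}X')^{-1/2}\|g\|_1 .$$
Here $\|g\|_2\le\|f\|_2$. Because $f\ge0$, we also have
$$\|g\|_1\le\|\chi f\|_1\le\langle f,\phi\rangle/\min_\Omega\phi .$$
By Lemma 7 and (H1), $\|A_R((1-\chi)f)\|_2\le2h_R(\theta)\|f\|_2$. Adding the two bounds and dividing by $h_R(\delta)$, we get
$$\|Sf\|_2\le e^{-\eta R}\|f\|_2+C_1D^{-1/2}\langle f,\phi\rangle.\tag{5}$$

Now $Sf\ge0$, and $\langle Sf,\phi\rangle=\langle f,S\phi\rangle=\langle f,\phi\rangle$. So (5) can be iterated with the same last term. This proves the claim with $C=C_1/(1-e^{-\eta R})$. ∎

Define the number of collisions
$$E(T)=\#\{(a,b)\in\Gamma_T^2:\ ba^{-1}\in\Gamma'\}.$$

**Proposition 9.** *For all $T\ge0$,*
$$\mathcal N(s,\Gamma')\ll De^{-2sT}E(T).\tag{6}$$
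*If $\theta$ is an ambient bound and $0<\eta<\delta-\theta$, then uniformly in $T,U\ge0$,*
$$\mathcal N(s,\Gamma')\ll e^{2(\delta-s)(T+U)}\Big(1+De^{-2\delta T}E(T)\,e^{-2\eta U}\Big).\tag{7}$$

*Proof.* Take $\Omega$ and $\chi$ so that (4) holds. Choose $r$ such that $\Omega$ lies in the image of $B(o,r)$. For bounded $T$ we have $E(T)\asymp1$, so it suffices to treat $T$ larger than a constant.

Put $t=T-2r$ and $K=\chi A_t\chi$. This self-adjoint operator has kernel
$$k_y(x)=\chi(x)\chi(y)\,\#\{\gamma\in\Gamma':d(x,\gamma y)\le t\}\ \ge0 .$$

*Upper bounds.* We claim that
$$\|k_y\|_2^2\ll E(T),\qquad\langle k_y,\phi\rangle\ll e^{\delta T}.\tag{8}$$
The kernel and $\phi$ are invariant under the deck group, so we may assume $y\in B(o,r)$. The support of $k_y$ is covered by the balls $\alpha B(o,r)$, with $\alpha\in\Gamma'\backslash\Gamma$.

If $x\in\alpha B(o,r)$ and $d(x,\gamma y)\le t$, then $|\gamma^{-1}\alpha|\le T$. So on this ball $k_y\le\nu(\alpha):=\#(\Gamma'\alpha\cap\Gamma_T)$. We have $\sum_\alpha\nu(\alpha)^2=E(T)$ and $\sum_\alpha\nu(\alpha)=\#\Gamma_T$. Since $\phi$ is bounded on $\Omega$, this proves (8).

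*Lower bound.* Let $\psi$ be a unit eigenfunction with eigenvalue at most $\lambda_s$. Write $\chi\psi=c\psi+w$ with $w\perp\psi$. Then $c\ge3/4$ by (4), and $\|w\|_2\le1$. By (H1) and (H2), for large $T$,
$$\|K\psi\|_2\ge\langle A_t\chi\psi,\chi\psi\rangle\ge\tfrac9{16}h_t(s)-h_t(\rho)\gg e^{sT}.\tag{9}$$

*Conclusion.* Sum the square of (9) over an orthonormal family of such eigenfunctions. The preimage of $\Omega$ has volume $D\operatorname{vol}\Omega$, so
$$\mathcal N(s,\Gamma')e^{2sT}\ll\|K\|_{HS}^2=\int_{M'}\|k_y\|_2^2\,dy\ll DE(T).$$
This is (6).

For (7), take $R$ and $S$ from Proposition 8, and let $m=\lceil U/R\rceil$. By (H1) and (H3), $S$ multiplies each $\psi$ by a factor at least $e^{-(\delta-s)R}$. Therefore
$$\mathcal N(s,\Gamma')\,e^{2sT-2(\delta-s)Rm}\ll\|KS^m\|_{HS}^2=\|S^mK\|_{HS}^2=\int_{M'}\|S^mk_y\|_2^2\,dy .$$
By Proposition 8 and (8), the integral is $\ll De^{-2\eta Rm}E(T)+e^{2\delta T}$. Rearranging gives (7). ∎

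**Proof of Theorem 1.** For the eigenvalue bound, use (7) with $T=0$ and $e^{2\eta U}=D$.

For the orbit count, let $f(x)=\#\{\gamma\in\Gamma':d(x,\gamma o)\le1\}$. On $M'$ we have $\|f\|_2\ll1$ and $\langle f,\phi\rangle\ll1$.

By unfolding, $\|A_R^mf\|_2^2=\langle A_R^{2m}f,f\rangle$ is a sum over $\gamma\in\Gamma'$. The term for $\gamma$ is the volume of the set of chains $(x_0,\dots,x_{2m})$ with
$$x_0\in B(o,1),\qquad x_{2m}\in B(\gamma o,1),\qquad d(x_i,x_{i+1})\le R.$$
Suppose $|\gamma|\le2m(R-2)$. Place $2m+1$ equally spaced points on $[o,\gamma o]$ and move each within a unit ball. This shows that the term is at least $v^{2m+1}$, where $v=\operatorname{vol}B(o,1)$. Proposition 8 now gives
$$\#\Gamma'_{2m(R-2)}\ll_R\big(h_R(\delta)/v\big)^{2m}\big(e^{-2\eta Rm}+D^{-1}\big).$$

Take $R$ so large that also $h_R(\delta)/v\le e^{(\delta+\varepsilon)(R-2)}$, and let $m=\lceil T/(2R-4)\rceil$. Then $\#\Gamma'_T\ll e^{(\delta+\varepsilon)T}(e^{-\eta T}+D^{-1})$. Finally take $\eta$ close to $\delta-\theta$ and rename $\varepsilon$. ∎

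**Proof of Theorem 2.** Let $o$ be the point defined by an integer vector $z$ with $Q(z)<0$. For $1\ne\gamma\in\Gamma(q)$ we have $|\gamma|>0$, because $\Gamma$ is torsion-free. The number
$$Q(\gamma z-z)=2|Q(z)|(\cosh|\gamma|-1)$$
is therefore positive. It is divisible by $q^2$, since $\gamma z-z\in q\mathbb Z^{n+1}$. Hence $|\gamma|\ge2\log q-O(1)$.

For large $q$ there is thus $T=\log q-O(1)$ with $E(T)=\#\Gamma_T\ll e^{\delta T}$. Apply (6). The finitely many remaining $q$ are absorbed in the constant. ∎

## 4. Subgroups of $\mathrm{SL}_2(\mathbb Z)$

In this section $\Lambda=\mathrm{SL}_2(\mathbb Z)$, $\Gamma'=\Gamma(q)$ and $o=i$. Thus $2\cosh|g|=\|g\|^2$ for the Frobenius norm. We may assume that $q$ is large.

**Proposition 10.** *If $1\le e^T\le q^3$, then*
$$E(T)\ll e^{\delta T}+q^\varepsilon\big(e^T/q+e^{3T}/q^6\big).$$
*The term $e^T/q$ may be omitted if $\Gamma$ has no parabolic elements.*

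The idea is that many collisions force many congruent triples, and these are rare even in $\Lambda$.

For $\gamma=1+qX\in\Lambda(q)$, the equation $\det\gamma=1$ gives $\operatorname{tr}X=-q\det X$. Hence
$$\operatorname{tr}\gamma=2+q^2t(\gamma),\qquad t(\gamma)\in\mathbb Z .$$
An element $\gamma\ne1$ is parabolic if $t(\gamma)=0$, and hyperbolic otherwise.

Call $\gamma_1\in\Lambda(q)$ *special* if there is $\gamma_2\in\Lambda(q)$, not commuting with $\gamma_1$, such that the integers
$$t_1=t(\gamma_1),\qquad t_2=t(\gamma_2),\qquad t_3=t(\gamma_1\gamma_2^{-1})$$
satisfy $0<|t_2|,|t_3|\le|t_1|$. This property is invariant under conjugation by $\Lambda$.

We use the following result, which goes back to Venkov and Pall.

> **[ELMV, Proposition 3.4].** Fix a nondegenerate integral ternary quadratic form $F$. Let $ax^2+bxy+cy^2$ be a nondegenerate integral binary form, and let $f^2$ be the largest square dividing $\gcd(a,b,c)$. The number of embeddings of the binary form into $(\mathbb Z^3,F)$, modulo $\mathrm{SO}_F(\mathbb Z)$, is $\ll_{F,\varepsilon} f\max(|a|,|b|,|c|)^\varepsilon$.

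**Lemma 11.** *For $t_1\neq0$, the special elements with $t(\gamma_1)=t_1$ form $O(t_1^2(q|t_1|)^\varepsilon)$ conjugacy classes of $\Lambda$.*

*Proof.* We count the pairs $(\gamma_1,\gamma_2)$ up to simultaneous conjugation. Let $F(Y)=-\det Y=\frac12\operatorname{tr}Y^2$ on the lattice of traceless integer matrices. Conjugation by $\Lambda$ gives a subgroup of finite index in $\mathrm{SO}_F(\mathbb Z)$.

Put $Y_i=(\gamma_i-\gamma_i^{-1})/q$. These matrices lie in the lattice, and $\gamma_i=\frac12(\operatorname{tr}\gamma_i+qY_i)$ is determined by $Y_i$ and $t_i$. The identity $\operatorname{tr}\gamma_1\gamma_2+\operatorname{tr}\gamma_1\gamma_2^{-1}=\operatorname{tr}\gamma_1\operatorname{tr}\gamma_2$ gives
$$F(xY_1+yY_2)=d_1x^2+2\beta xy+d_2y^2,$$
where
$$d_i=t_i(q^2t_i+4),\qquad\beta=q^2t_1t_2+2(t_1+t_2-t_3).$$

*This binary form is nondegenerate.* The matrices $Y_1,Y_2$ do not commute, so they are linearly independent. If the form were degenerate, there would be a rational nilpotent $Z\ne0$ with $Y_1Z+ZY_1=\operatorname{tr}(Y_1Z)\cdot1=0$. Then $Y_1$, and hence $\gamma_1$, would preserve the rational line $\ker Z$. This is impossible for a hyperbolic element of $\Lambda$.

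So each $(t_2,t_3)$ contributes $O(f(q|t_1|)^\varepsilon)$ classes, where $f^2$ is the largest square dividing $\gcd(d_1,2\beta,d_2)$.

*Size of $f$.* If $t_2\ne t_1$, then $f^2$ divides $t_1^2d_2-t_2^2d_1=4t_1t_2(t_1-t_2)\ne0$. If $t_2=t_1$, then $f^2$ divides $2d_1-2\beta=4t_3\ne0$. In both cases $f\ll|t_1|^{3/2}$.

*Summation.* Since $f^2\mid d_1$, there are $O((q|t_1|)^\varepsilon)$ possible values of $f$. Fix one.

The two factors of $d_2=t_2(q^2t_2+4)$ have greatest common divisor dividing $4$. So the condition $f^2\mid d_2$ leaves at most two classes for $t_2$ modulo each odd prime power in $f^2$, and $O(1)$ classes modulo the power of $2$. This makes $O(f^\varepsilon)$ classes modulo $f^2$. Given $t_2$, the condition $f^2\mid2\beta$ leaves at most four classes for $t_3$ modulo $f^2$.

This value of $f$ therefore contributes
$$\ll(q|t_1|)^{\varepsilon}f\,(1+|t_1|/f^2)^2\ll(q|t_1|)^\varepsilon(f+t_1^2)\ll(q|t_1|)^\varepsilon t_1^2 .\qquad∎$$

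**Proof of Proposition 10.** *Step 1: pairs with a given quotient.* For $\gamma\in\Lambda$,
$$\#\{(a,b)\in\Lambda_T^2:ba^{-1}=\gamma\}\ll e^{T-|\gamma|/2},\tag{10}$$
and this set is empty if $|\gamma|>2T$. Indeed, $ao$ is within distance $T$ of both $o$ and $\gamma^{-1}o$. If $z$ is the midpoint of these two points, the hyperbolic median formula gives $\cosh d(ao,z)\le\cosh T/\cosh(|\gamma|/2)$. The orbit $\Lambda o$ is uniformly discrete with finite stabilizers, so (10) follows by comparing areas.

*Step 2: parabolic quotients.* A parabolic element of $\Lambda(q)$ has the form
$$\gamma=1+qk\begin{pmatrix}-uv&u^2\\-v^2&uv\end{pmatrix},\qquad k\ne0,\quad\gcd(u,v)=1,$$
and $e^{|\gamma|/2}\asymp q|k|(u^2+v^2)$. Summing (10) over those with $|\gamma|\le 2T$ gives $O((1+T)^2e^T/q)$ pairs.

*Step 3: special quotients.* Let $\mathcal C$ be the conjugacy class of a hyperbolic $\gamma_0\in\Lambda$ with translation length $\ell\le2T$. If $go$ is at distance $r$ from the axis of $\gamma_0$, then
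$$\sinh(|g^{-1}\gamma_0g|/2)=\sinh(\ell/2)\cosh r,\qquad \sinh(\ell/2)\asymp|\operatorname{tr}\gamma_0|.$$
The tube of radius $r+1$ about the closed geodesic in $\langle\gamma_0\rangle\backslash\mathbb H$ has area $2\ell\sinh(r+1)$. Comparing areas again,
$$\#\{\gamma\in\mathcal C:|\gamma|\le x\}\ll\ell\,e^{x/2}/|\operatorname{tr}\gamma_0|.$$
Summing (10) over unit ranges of $|\gamma|$, we find $O((1+T)^2e^T/|\operatorname{tr}\gamma_0|)$ pairs with quotient in $\mathcal C$.

A special class that occurs has $0<|t|\ll e^T/q^2$ and trace of size $\asymp q^2|t|$. By Lemma 11, the number of pairs in $\Lambda_T^2$ with special quotient is
$$\ll q^\varepsilon\sum_{0<|t|\ll e^T/q^2}t^2\cdot\frac{e^T}{q^2|t|}\ll q^\varepsilon e^{3T}/q^6 .$$

*Step 4: the remaining pairs.* Call a pair $\{a,b\}\subset\Gamma_T$ of distinct elements congruent modulo $q$ *exceptional* if $ba^{-1}$ or $ab^{-1}$ is parabolic or special. We claim that any three distinct congruent elements of $\Gamma_T$ contain an exceptional pair.

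We may assume that all their quotients are hyperbolic. Label the elements $a,b,c$ so that $\gamma_1=ba^{-1}$ has the largest $|t|$, and put $\gamma_2=ca^{-1}$. The translation lengths of $\gamma_1$, $\gamma_2$ and $\gamma_1\gamma_2^{-1}=bc^{-1}$ all lie between $4\log q-O(1)$ and $2T\le6\log q$.

If $\gamma_1$ and $\gamma_2$ commuted, they would share an axis, and one of these three lengths would be the sum of the other two. This is impossible for large $q$. So $\gamma_1$ is special, which proves the claim.

Suppose a coset of $\Gamma(q)$ contains $\nu$ elements of $\Gamma_T$. Its non-exceptional pairs form a triangle-free graph, so by Mantel's theorem there are at most $\nu^2/4$ of them. The coset therefore has at least $\nu^2/4-\nu/2$ exceptional pairs. Summing over cosets,
$$E(T)\le2\,\#\Gamma_T+4\,\#\{\text{exceptional pairs}\}.$$
Steps 2 and 3 finish the proof. Step 2 is not needed if $\Gamma$ has no parabolic elements. ∎

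**Proof of Theorem 3.** By strong approximation [MVW], the image of $\Gamma$ in $\mathrm{SL}_2(\mathbb Z/q)$ has bounded index. So $D_q\asymp q^3$.

Take $e^T=q^\tau$. Our choice of $\tau$ ensures $\tau\le3$ and $3\tau-6\le\delta\tau$. When $\Gamma$ has cusps it also ensures $\tau-1\le\delta\tau$. Proposition 10 gives $E(T)\ll q^{\delta\tau+\varepsilon}$, and (6) gives part (a).

For (b), put $\theta=39/64$. Since $\delta>\theta>3/5$, we have $\tau=6/(3-\delta)$ and $3-\delta\tau=9(1-\delta)/(3-\delta)\geq0$. Apply (7) with $e^{2\eta U}=q^{3-\delta\tau}$ and $\eta$ close to $\delta-\theta$. This gives $\mathcal N(s,\Gamma(q))\ll q^{\kappa(\delta-s)+\varepsilon}$, where
$$\kappa=2\tau+\frac{3-\delta\tau}{\delta-\theta}=\frac{3(3+\delta-4\theta)}{(3-\delta)(\delta-\theta)}=\frac3{\eta_*}.\qquad∎$$

## 5. Proof of Corollary 5

The eigenfunctions with eigenvalue at most $\lambda_s$ span a representation of the deck group. Let $\sigma$ be an irreducible subrepresentation.

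**(a)** The group $\Gamma/\Gamma(q)$ has bounded index in $\mathrm{SL}_2(\mathbb Z/q)$. By Frobenius reciprocity, $\sigma$ occurs in the restriction of an irreducible representation $\tilde\sigma$ of $\mathrm{SL}_2(\mathbb Z/q)$ with $\dim\tilde\sigma\ll\dim\sigma$. Let $q'\mid q$ be the exact level of $\tilde\sigma$.

We have the standard bound $\dim\tilde\sigma\gg (q')^{1-\varepsilon}$. Indeed, $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has a primitive $q'$-th root of unity as an eigenvalue in $\tilde\sigma$, and it is conjugate to its $a^2$-th power for every unit $a$.

The functions in $\sigma$ are $\Gamma(q')$-invariant, so Theorem 3(b) gives
$$(q')^{1-\varepsilon}\ll\dim\sigma\le\mathcal N(s,\Gamma(q'))\ll (q')^{3(\delta-s)/\eta_*+\varepsilon}.$$
Since $3(\delta-s)/\eta_*<1$, the level $q'$ is bounded independently of $q$. Let $q_0$ be a common multiple of its possible values.

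**(b)** For large $p$, strong approximation gives $\Gamma/\Gamma(p)\cong\Omega_Q(\mathbb F_p)$, of order $\asymp p^{n(n+1)/2}$; see [Ma, §2]. Suppose $\sigma$ is nontrivial, and let $\Gamma'\lhd\Gamma$ be its kernel and $D=[\Gamma:\Gamma']$. We claim that $\dim\sigma\gg D^{c_n}$.

For $n\ge4$, every nontrivial representation of $\Omega_Q(\mathbb F_p)$ has dimension $\gg p^{n-2}$ [Ma, §2], which gives the claim.

For $n=3$, the group is a central quotient of $\mathrm{SL}_2(\mathbb F_{p^2})$ or of $\mathrm{SL}_2(\mathbb F_p)^2$. A nontrivial representation of $\mathrm{SL}_2(\mathbb F_r)$ has dimension at least $(r-1)/2$. Applying this to each factor on which $\sigma$ is nontrivial gives the claim.

In both cases $D\ge\dim\sigma\gg p$. Theorem 1 gives
$$D^{c_n}\ll\dim\sigma\le\mathcal N(s,\Gamma')\ll D^{(\delta-s)/\eta}.$$
For $\eta$ close to $\delta-\theta$ the last exponent is less than $c_n$. So $p$ is bounded. ∎

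## 6. Proof of Theorem 4

**Construction.** Let $Q=x_1^2+\dots+x_n^2-x_0^2$. Let $P\subset\mathbb H$ be the hyperplane $x_n=0$, and take $o\in P$. Let $H\cong\mathrm{SO}(n-1,1)^\circ$ be the subgroup fixing the $n$-th basis vector.

Pairs of fixed points of loxodromic elements of a lattice are dense. So we can choose a loxodromic $g\in\Lambda$ with neither fixed point in $\partial P$. For large $k$ put
$$\Gamma_1=H\cap\Lambda(k),\qquad\Gamma_2=\langle g^k\rangle,\qquad\Gamma=\langle\Gamma_1,\Gamma_2\rangle .$$
Here the subscripts $1,2$ are labels, not radii. The group $\Gamma_1$ is a torsion-free lattice in $H$. It is geometrically finite in $\mathbb H$, with critical exponent $n-2>\rho$.

The sets $P$ and $\langle g\rangle o$ have no common limit point. So the Gromov products $(x|y)_o$, for $x\in P$ and $y\in\langle g\rangle o$, are bounded. Also, the least displacement $|\gamma|$ of a nontrivial element of $\Gamma_1\cup\Gamma_2$ tends to infinity with $k$.

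We apply the local-to-global principle for broken geodesics with long sides and bounded Gromov products at the corners [GH, Chapter 5]. It gives a constant $C$, independent of large $k$, with the following property. For every alternating product $\gamma=a_1\cdots a_j$ of nontrivial elements of $\Gamma_1$ and $\Gamma_2$,
$$|\gamma|\ge\sum_i(|a_i|-C)>0,\tag{11}$$
and $[o,\gamma o]$ lies within distance $C$ of the broken geodesic through the points $a_1\cdots a_io$. In particular $\Gamma=\Gamma_1*\Gamma_2$, so $\Gamma$ is finitely generated and torsion-free.

**Geometric finiteness.** Let $L$ be the axis of $g$. By the above, all geodesics between points of $\Gamma o$ lie in a bounded neighbourhood of $\Gamma(P\cup L)$. The convex hull of $\Gamma o$ lies within bounded distance of the union of these geodesics. Bounded neighbourhoods of $P$ modulo $\Gamma_1$, and of $L$ modulo $\Gamma_2$, have finite volume. So the unit neighbourhood of the convex core of $\Gamma$ has finite volume.

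**Zariski density.** By Borel's density theorem, the Lie algebra of the Zariski closure contains the maximal subalgebra $\mathfrak h=\mathfrak{so}(n-1,1)$. It also contains $\mathrm{Ad}(g^k)\mathfrak h$, which differs from $\mathfrak h$ because $g^kP\ne P$. So $\Gamma$ is Zariski dense.

**Critical exponent.** Put $Z_i(x)=\sum_{1\ne\gamma\in\Gamma_i}e^{-x|\gamma|}$. At $x=n-2+\varepsilon$, both sums are bounded by tails of convergent series, so they tend to $0$ as $k\to\infty$. By (11), the Poincaré series of $\Gamma$ is at most
$$1+2\sum_{j\ge1}\big(e^{xC}\max(Z_1(x),Z_2(x))\big)^j,$$
which is finite for large $k$. Fix such a $k$. Then $\delta\le n-2+\varepsilon$.

The Poincaré series is also at least $\sum_j(Z_1(x)Z_2(x))^j$. Since $Z_1(x)\to\infty$ as $x\downarrow n-2$, we get $\delta>n-2$.

**Many eigenvalues.** Fix $s\in(\rho,n-2)$. On $L^2(\Gamma_1\backslash\mathbb H)$, the operator $A_1$ has norm $h_1(n-2)>h_1(s)$. So there is a unit vector $u$, supported in the image of some ball $B(o,r)$, with $\mu:=\|A_1u\|_2>h_1(s)$.

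Put $\Xi=\Gamma_1\Gamma(p)$ and form $u^\sharp$ on $\Xi\backslash\mathbb H$ as in Lemma 6. Pull it back to $\Gamma(p)\backslash\mathbb H$ and normalize. This gives a unit vector $w$, supported in $\Xi B(o,r)$, with $\|A_1w\|_2\ge\mu$.

For $\alpha\in\Gamma/\Xi$ put $w_\alpha(x)=w(\alpha^{-1}x)$. This function is supported in $\alpha\Xi B(o,r)$. Each point lies in at most $C'=\#\{\gamma\in\Gamma:|\gamma|\le2r\}$ of these sets. By Cauchy–Schwarz, every unit vector $\psi$ therefore satisfies
$$\sum_\alpha|\langle w_\alpha,\psi\rangle|^2\le C'.\tag{12}$$

Let $\Pi$ be the spectral projection of $\Gamma(p)\backslash\mathbb H$ onto $[0,\lambda_s]$. By (H1),
$$\mu^2\le\|A_1w_\alpha\|_2^2\le h_1(2\rho)^2\|\Pi w_\alpha\|_2^2+h_1(s)^2 .$$
So $\|\Pi w_\alpha\|_2^2\gg1$, uniformly in $p$ and $\alpha$. Summing (12) over an orthonormal basis of the range of $\Pi$ gives
$$[\Gamma:\Xi]\ll\sum_\alpha\|\Pi w_\alpha\|_2^2\le C'\mathcal N(s,\Gamma(p)).$$

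By strong approximation [MVW], $D_p\asymp p^{n(n+1)/2}$. The image of $\Gamma_1$ modulo $p$ has order $O(p^{n(n-1)/2})$. Hence $[\Gamma:\Xi]\gg p^n\asymp D_p^{2/(n+1)}$. ∎
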